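\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{mainagain}{Theorem 1.1}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\weight}{weight}

\title[Ranks of Direct Powers]{Ranks of Direct Powers of Groups \\ without Finite Quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

For a finitely generated group $G$, write $\rank(G)$ for the size of a smallest generating set. The ranks of the direct powers $G, G^2, G^3, \ldots$ form the \emph{growth sequence} of $G$. In \cite{wiegold}, J. Wiegold showed that the growth sequence of a nontrivial finite group is either linear or logarithmic, and in 1978 he and J. S. Wilson \cite{ww} took up the same problem for infinite groups. We settle the case that their work left open.

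If $G$ is not perfect, then its abelianization forces $\rank(G^n)$ to grow linearly. If $G$ is perfect, Wiegold and Wilson proved that $\rank(G^n)=O(\log n)$. When $G$ has a nontrivial finite quotient $S$, this is the right order of growth. Indeed, if $m$ elements generate $S^n$ then their $n$ coordinate projections are distinct elements of $S^m$, so
\begin{equation}\label{pigeonhole}
\rank(G^n)\geq \rank(S^n)\geq \log_{|S|} n.
\end{equation}
This leaves the groups that have no nontrivial finite quotient. The question is whether their growth sequences are always bounded, or whether they can be logarithmic or of some intermediate order. Our main result is that they are always bounded. In the statement, $\weight(G)$ is the least number of elements whose normal closure is $G$; it is at most $\rank(G)$.

\begin{theorem}\label{main}
If $G$ is a finitely generated group with no nontrivial finite quotient, then for every $n\geq 1$,
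$$\rank(G^n)\leq \rank(G)+4\weight(G)+1.$$
In particular, the growth sequence of $G$ is eventually constant.
\end{theorem}

Thus the growth sequence of every finitely generated group is linear, logarithmic or eventually constant.

Bounded growth sequences were previously known under additional hypotheses. Wiegold and Wilson showed that $\rank(G^n)\leq\rank(G)+1$ if $G$ is infinite and simple, or if $G$ is perfect and has an element whose order is infinite in every nontrivial quotient. The growth sequence is also bounded when $G$ maps onto its own square, as in the examples of Tyrer Jones \cite{tj} and Baumslag--Miller \cite{bm}. Further work on infinite groups can be found in \cite{sw,obraztsov,erfanian,wise}, and Bridson \cite{bridson} gives a more recent account of the results of \cite{ww}. For a general group without finite quotients, we know of no improvement in the literature on the order $\log n$.

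Our argument does not require the factors to be isomorphic, and it gives a uniform bound in the presence of finite quotients as well.

\begin{theorem}\label{products}
Let $G_1,\ldots,G_n$ be perfect groups of rank at most $d$ and weight at most $w$. Let $k\geq 1$ be an integer such that $|S|^k\geq n$ for every finite simple quotient $S$ of every $G_i$. Then
$$\rank(G_1\times\cdots\times G_n)\leq d+4w+k.$$
\end{theorem}

For instance, any finite direct product of $2$-generator groups without nontrivial finite quotients is generated by $11$ elements. Another consequence is that finite quotients determine every growth sequence up to an additive error that depends only on the rank.

\begin{cor}\label{finitequotient}
Every finitely generated group $G$ has a finite quotient $Q$ such that for all $n\geq 1$,
$$\rank(Q^n)\leq\rank(G^n)\leq\rank(Q^n)+6\rank(G).$$
\end{cor}

Here is an outline of the proof of Theorem \ref{main}. As in \cite{ww} and \cite{bridson}, we start with the diagonal copy of $G$ in $G^n$. To complete it to a generating set using $m$ more elements, one needs $n$ tuples in $G^m$ that remain distinct in every simple quotient of $G$. We choose the tuples one at a time. Each simple quotient is infinite, so it has room for a new tuple, and by compactness there is a finite list of candidates one of which works in any given simple quotient. There is no bound on the length of this list. However, if the earlier tuples never become trivial in a simple quotient, a cut and paste argument shows that a shortest list has at most three entries. We concatenate these to form the new tuple, after adjusting them so that the nontriviality needed for the next step is retained.

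Section \ref{prelims} contains background on maximal normal subgroups and on subgroups of direct products. The cut and paste argument is in Section \ref{shortlists} and the adjustment is in Section \ref{adjusting}. The results stated above are proved in Section \ref{proofs}. An appendix extends Theorem \ref{main} to rings, Lie rings and other Maltsev algebras, whose growth sequences were studied by Quick--Ru\v{s}kuc \cite{qr} and Kearnes--Kiss--Szendrei \cite{kks}.

\section{Preliminaries}\label{prelims}

The material in this section is standard, but we include the short proofs.

\subsection{The Space of Simple Quotients}
Let $G$ be a finitely generated perfect group and let $X$ be the set of its maximal proper normal subgroups. For a normal subgroup $N$ of $G$, set
$$V(N)=\{M\in X : N\subset M\}.$$
We call the sets $V(N)$ \emph{closed}. This is the analogue of the Zariski topology on the maximal ideals of a ring.

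\begin{lemma}[Compactness]\label{compactness}
Finite unions and arbitrary intersections of closed sets are closed, and $V(N)=\emptyset$ if and only if $N=G$. If a family of closed sets has empty intersection, then so does some finite subfamily.
\end{lemma}

\begin{proof}
The intersection of the sets $V(N_\alpha)$ is $V(N)$, where $N$ is generated by the $N_\alpha$. If $M\in X$ contains neither $N_1$ nor $N_2$, then both subgroups map onto the perfect group $G/M$. Hence so does $[N_1,N_2]\subset N_1\cap N_2$. This shows that $V(N_1)\cup V(N_2)=V(N_1\cap N_2)$.

Since $G$ is finitely generated, Zorn's Lemma places each proper normal subgroup inside a maximal one, so $V(N)=\emptyset$ only if $N=G$. Finally, if the $N_\alpha$ generate $G$ then finitely many of them do.
\end{proof}

Two tuples $x,y\in G^m$ \emph{agree at} $M\in X$ if they have the same image in $(G/M)^m$. The set of all such $M$ will be written $E(x,y)$. It is closed, being equal to $V(N)$ for $N$ the normal closure of the entries of $x^{-1}y$. If $Z\subset E(x,y)$, we write \emph{$x\equiv y$ on $Z$}. We denote the identity of $G^m$ by $1$. Note that $x$ \emph{normally generates} $G$, in the sense that the normal closure of its entries is $G$, exactly when $E(x,1)=\emptyset$.

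The next lemma is a form of the Chinese Remainder Theorem.

\begin{lemma}[Patching]\label{patching}
Let $Z_1,Z_2\subset X$ be disjoint closed sets and let $x_1,x_2\in G^m$. Then there is some $y\in G^m$ with $y\equiv x_1$ on $Z_1$ and $y\equiv x_2$ on $Z_2$.
\end{lemma}

\begin{proof}
Write $Z_i=V(N_i)$. Then $V(N_1N_2)=\emptyset$, so $N_1N_2=G$. We can therefore write $x_1^{-1}x_2=\nu_1\nu_2$, where the entries of $\nu_i$ lie in $N_i$. Take $y=x_1\nu_1=x_2\nu_2^{-1}$.
\end{proof}

\subsection{Generating a Direct Product}
Generation of a product of perfect groups can be tested two factors at a time; compare the proof of \cite[Proposition 2.6]{bridson}.

\begin{lemma}\label{pairs}
Let $G_1,\ldots,G_n$ be perfect groups, where $n\geq2$. If a subgroup $K\subset G_1\times\cdots\times G_n$ projects onto $G_i\times G_j$ for all $i\neq j$, then it is the whole product.
\end{lemma}

\begin{proof}
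Fix $i$. For each $j\neq i$, the kernel $K_j$ of the projection $K\to G_j$ maps onto $G_i$. As $G_i$ is perfect, an iterated commutator of all these normal subgroups also maps onto $G_i$. It is contained in $\bigcap_{j\neq i}K_j=K\cap G_i$, so $G_i\subset K$.
\end{proof}

Now let $F$ be a finitely generated free group, and for $1\leq i\leq n$ let $\rho_i:F\to G_i$ be an epimorphism onto a perfect group, with kernel $R_i$. We refer to the image of $(\rho_1,\ldots,\rho_n):F\to G_1\times\cdots\times G_n$ as the \emph{diagonal}. When all the $\rho_i$ are equal, this has its usual meaning.

\begin{definition}
A sequence $x_1,\ldots,x_r\in F^m$, where $r\leq n$, is \emph{separated} if whenever $j<i\leq r$ and $M$ is a maximal proper normal subgroup of $F$ containing $R_iR_j$, the tuples $x_i$ and $x_j$ have different images in $(F/M)^m$.
\end{definition}

\begin{prop}\label{criterion}
Suppose that $x_1,\ldots,x_n\in F^m$ is separated, and write $x_i=(x_{i1},\ldots,x_{im})$. Then $G_1\times\cdots\times G_n$ is generated by the diagonal and the $m$ elements
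$$\big(\rho_1(x_{1l}),\ldots,\rho_n(x_{nl})\big),\qquad 1\leq l\leq m.$$
\end{prop}

\begin{proof}
The case $n=1$ is clear. Otherwise, fix $j<i$ and let $L\subset G_i\times G_j$ be the projection of the subgroup in question. Since $L$ maps onto $G_i$, the subgroup $N=\{g\in G_i:(g,1)\in L\}$ is normal in $G_i$. Using the diagonal, we see that $N$ contains $\rho_i(R_j)$. It also contains each $\rho_i(x_{il}x_{jl}^{-1})$, because
$$\big(\rho_i(x_{il}),\rho_j(x_{jl})\big)\cdot\big(\rho_i(x_{jl}),\rho_j(x_{jl})\big)^{-1}\in L.$$
By separation, $\rho_i^{-1}(N)$ lies in no maximal proper normal subgroup of $F$. So $N=G_i$, and as $L$ maps onto $G_j$ we have $L=G_i\times G_j$. Now apply Lemma \ref{pairs}.
\end{proof}

\begin{example}
When all the $\rho_i$ are the same map $F\to G$, we may regard the $x_i$ as elements of $G^m$, and separation means that $E(x_i,x_j)=\emptyset$ for $i\neq j$. If $a\in G^w$ normally generates $G$, then the $2^r$ tuples in $\{1,a\}^r\subset G^{rw}$ are separated. If $g\in G$ has infinite order in every nontrivial quotient, then $g,g^2,\ldots,g^n$ are separated. These two observations recover the logarithmic bound and the bound $\rank(G)+1$ of \cite{ww}.
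\end{example}

\section{Short Lists of Candidates}\label{shortlists}

In this section and the next, we fix a finitely generated perfect group $G$ and a tuple $a\in G^w$ that normally generates it, so that
\begin{equation}\label{twotuples}
E(a,1)=\emptyset.
\end{equation}
We will be looking for tuples that differ from finitely many given ones on given closed subsets of $X$. The following notation records such a requirement.

\begin{definition}
An \emph{obstacle} in $G^m$ is a finite set $\CA$ of pairs $(c,Z)$, where $c\in G^m$ and $Z\subset X$ is closed. For $x\in G^m$, we set
$$\CA(x)=\bigcup_{(c,Z)\in\CA}\big(Z\cap E(x,c)\big),\qquad \CA^+(x)=\CA(x)\cup E(x,1).$$
We say that $\CA$ is \emph{locally avoidable} if for each $M\in X$ there is some $x\in G^m$ with $M\notin\CA(x)$.
\end{definition}

One should think of $\CA(x)$ as the set where $x$ runs into the obstacle. Both $\CA(x)$ and $\CA^+(x)$ are closed. We will use repeatedly that whether $M$ belongs to either of them depends only on the image of $x$ in $(G/M)^m$.

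If $\CA$ is locally avoidable, compactness provides a finite list of tuples, one of which avoids $\CA$ at any given point of $X$. The next result reduces this list to a single tuple, at the price of two auxiliary tuples that are tested against a second obstacle.

\begin{prop}[Three Candidates Suffice]\label{three}
Let $\CA$ be a locally avoidable obstacle in $G^k$ and let $\CB$ be an obstacle in $G^w$ with $\CB(1)=\emptyset$. Then there are $t\in G^k$ and $u,v\in G^w$ such that
$$\CA(t)\cap\CB^+(u)\cap\CB^+(v)=\emptyset.$$
\end{prop}

\begin{proof}
The closed sets $\CA(t)$, $t\in G^k$, have empty intersection. So by Lemma \ref{compactness}, for some $r\geq1$ there are $t_1,\ldots,t_r\in G^k$ and $u,v\in G^w$ with
\begin{equation}\label{list}
\CA(t_1)\cap\cdots\cap\CA(t_r)\cap\CB^+(u)\cap\CB^+(v)=\emptyset.
\end{equation}
Choose such a list with $r$ minimal, and assume for a contradiction that $r\geq2$. Let $Y=\CA(t_3)\cap\cdots\cap\CA(t_r)$, with $Y=X$ if $r=2$. By \eqref{list}, the closed sets
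$$Z_1=Y\cap\CA(t_1)\cap\CB^+(u),\qquad Z_2=Y\cap\CA(t_2)\cap\CB^+(v)$$
are disjoint. Lemma \ref{patching} gives some $v'\in G^w$ with
$$v'\equiv a\ \text{ on } Z_1,\qquad v'\equiv 1\ \text{ on } Z_2.$$

By definition, $\CB^+(v')$ is the union of the closed sets $W_1=E(v',1)$ and $W_2=\CB(v')$. Since $\CB(1)=\emptyset$, no point at which $v'$ agrees with $1$ lies in $\CB(v')$. Hence $W_2$ is disjoint from both $W_1$ and $Z_2$. Moreover, $W_1$ is disjoint from $Z_1$, by \eqref{twotuples}. To summarize,
\begin{equation}\label{disjoint}
W_1\cap W_2=\emptyset,\qquad W_1\cap Z_1=\emptyset,\qquad W_2\cap Z_2=\emptyset.
\end{equation}
The first of these allows us to apply Lemma \ref{patching} again, obtaining $t'\in G^k$ and $u'\in G^w$ with
$$(t',u')\equiv(t_1,u)\ \text{ on } W_1,\qquad (t',u')\equiv(t_2,v)\ \text{ on } W_2.$$

We claim that
$$Y\cap\CA(t')\cap\CB^+(u')\cap\CB^+(v')=\emptyset.$$
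A point $M$ of this intersection lies in $W_1$ or in $W_2$. If $M\in W_1$, then $(t',u')$ agrees with $(t_1,u)$ at $M$, so $M\in Y\cap\CA(t_1)\cap\CB^+(u)=Z_1$. If $M\in W_2$, then $(t',u')$ agrees with $(t_2,v)$ at $M$, so $M\in Z_2$. Both possibilities are excluded by \eqref{disjoint}, which proves the claim. But now $t',t_3,\ldots,t_r$ and $u',v'$ form a shorter list satisfying \eqref{list}. Therefore $r=1$.
\end{proof}

\section{Normally Generating Candidates}\label{adjusting}

Proposition \ref{three} cannot be iterated as it stands. The tuples $u$ and $v$ may agree with $1$ somewhere, so adding them to $\CB$ may destroy the hypothesis that $\CB(1)=\emptyset$. We correct this by doubling their length. The doubling is needed only once: at every step we look for $u$ and $v$ in $G^w\times\{1\}\subset G^{2w}$, and only afterwards fill in the last $w$ coordinates.

\begin{lemma}\label{pushoff}
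Let $\CC$ be an obstacle in $G^{2w}=G^w\times G^w$, let $u\in G^w$, and let $Z$ be a closed set disjoint from $\CC^+(u,1)$. Then there is a tuple $p\in G^{2w}$ that normally generates $G$ and satisfies $Z\cap\CC(p)=\emptyset$.
\end{lemma}

\begin{proof}
The closed set $E(u,1)$ is contained in $\CC^+(u,1)$, so it is disjoint from $Z$. By Lemma \ref{patching}, there is some $f\in G^w$ with $f\equiv 1$ on $Z$ and $f\equiv a$ on $E(u,1)$. Set $p=(u,f)$. Then
$$E(p,1)=E(u,1)\cap E(f,1)\subset E(a,1)=\emptyset,$$
so $p$ normally generates. Since $p\equiv(u,1)$ on $Z$, we also have $Z\cap\CC(p)=Z\cap\CC(u,1)=\emptyset$.
\end{proof}

\begin{prop}[Inductive Step]\label{step}
Let $\CA$ be a locally avoidable obstacle in $G^k$ and let $\CC$ be an obstacle in $G^{2w}$ with $\CC(1)=\emptyset$. Then there are $t\in G^k$ and $p,q\in G^{2w}$ such that each of $p$ and $q$ normally generates $G$ and
$$\CA(t)\cap\CC(p)\cap\CC(q)=\emptyset.$$
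\end{prop}

\begin{proof}
Define an obstacle in $G^w$ by
$$\CB=\big\{\big(c,\ Z\cap E(c',1)\big) : \big((c,c'),Z\big)\in\CC\big\}.$$
For all $u\in G^w$ we have $\CB(u)=\CC(u,1)$ and $\CB^+(u)=\CC^+(u,1)$. In particular $\CB(1)=\emptyset$, so Proposition \ref{three} gives $t\in G^k$ and $u,v\in G^w$ with
$$\CA(t)\cap\CC^+(u,1)\cap\CC^+(v,1)=\emptyset.$$
Apply Lemma \ref{pushoff} to $u$ and the closed set $\CA(t)\cap\CC^+(v,1)$. This gives a normally generating tuple $p$ with
$$\CA(t)\cap\CC(p)\cap\CC^+(v,1)=\emptyset.$$
A second application, to $v$ and the closed set $\CA(t)\cap\CC(p)$, gives $q$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofs}

We first prove Theorem \ref{products} in a slightly more precise form. To recover the statement in the introduction, take $F$ to have rank $d$, so that the diagonal is generated by $d$ elements.

\begin{theorem}\label{precise}
Let $F$ be a finitely generated free group and let $\rho_i:F\to G_i$, $1\leq i\leq n$, be epimorphisms onto perfect groups of weight at most $w$. Suppose that $k\geq1$ and that $|S|^k\geq n$ for every finite simple quotient $S$ of every $G_i$. Then $G_1\times\cdots\times G_n$ is generated by the diagonal and $4w+k$ further elements.
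\end{theorem}

\begin{proof}
By Proposition \ref{criterion}, it is enough to construct a separated sequence
$$x_i=(t_i,p_i,q_i)\in F^k\times F^{2w}\times F^{2w},\qquad 1\leq i\leq n.$$
We do this by induction, requiring in addition that
\begin{equation}\label{invariant}
\text{each of $\rho_i(p_i)$ and $\rho_i(q_i)$ normally generates $G_i$.}
\end{equation}

Suppose that $x_j$ has been chosen for all $j<i$. We work in the group $G=G_i$ and its space $X$ of maximal normal subgroups. For $j<i$, let $Z_j=V(\rho_i(R_j))\subset X$, where as before $R_j=\ker\rho_j$. Define obstacles in $G^k$ and $G^{2w}$ by
\begin{align*}
\CA&=\{(\rho_i(t_j),Z_j):j<i\},\\
\CC&=\{(\rho_i(p_j),Z_j):j<i\}\cup\{(\rho_i(q_j),Z_j):j<i\}.
\end{align*}
When $i=1$, both are empty.

For each $M\in X$, the set $(G/M)^k$ has at least $n$ elements, while $\CA$ has at most $n-1$. So $\CA$ is locally avoidable. If $M\in Z_j$, then $\rho_i^{-1}(M)$ is a proper normal subgroup of $F$ containing $R_j$. By \eqref{invariant} for the index $j$, this subgroup contains neither all the entries of $p_j$ nor all the entries of $q_j$. Hence $\CC(1)=\emptyset$.

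Let $(t,p,q)$ be given by Proposition \ref{step}, and let $x_i=(t_i,p_i,q_i)$ be any lift of it under $\rho_i$. Then \eqref{invariant} holds for the index $i$. To check separation, suppose that $j<i$ and that $x_i$ and $x_j$ have the same image modulo a maximal proper normal subgroup $\widetilde M\supset R_iR_j$ of $F$. Then $M=\rho_i(\widetilde M)$ is a point of $Z_j$ at which $t$, $p$ and $q$ agree with $\rho_i(t_j)$, $\rho_i(p_j)$ and $\rho_i(q_j)$, respectively. So $M$ lies in $\CA(t)\cap\CC(p)\cap\CC(q)$, which is empty. This contradiction completes the induction.
\end{proof}

The main result follows at once.

\begin{mainagain}
If $G$ is a finitely generated group with no nontrivial finite quotient, then $\rank(G^n)\leq\rank(G)+4\weight(G)+1$ for every $n\geq1$. In particular, the growth sequence of $G$ is eventually constant.
\end{mainagain}

\begin{proof}
Every nontrivial finitely generated abelian group has a nontrivial finite quotient, so $G$ is perfect. Theorem \ref{products} therefore applies with $k=1$, whatever the value of $n$. Since $G^{n+1}$ maps onto $G^n$, the growth sequence is nondecreasing, and being bounded it is eventually constant.
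\end{proof}

\begin{proof}[Proof of Corollary \ref{finitequotient}]
The first inequality holds for any quotient $Q$. For the second, we may assume that $d=\rank(G)\geq1$ and $n\geq2$.

If $G$ has no nontrivial finite quotient, take $Q$ to be trivial; then $\rank(G^n)\leq5d+1\leq 6d$. If $G$ is perfect and has a nontrivial finite quotient, let $Q$ be one of least order. By \eqref{pigeonhole}, Theorem \ref{products} applies with $k=\rank(Q^n)$, and gives $\rank(G^n)\leq\rank(Q^n)+5d$.

Assume now that $G$ is not perfect. Write $G'$ for its commutator subgroup and let $r=\rank(G/G')$. For some prime $\ell$, the group $Q=(\BZ/\ell\BZ)^r$ is a quotient of $G$, and $\rank(Q^n)=nr$. Choose $b_1,\ldots,b_r\in G$ that generate $G$ modulo $G'$, and let $N$ be their normal closure. Then $NG'=G$, so $P=G/N$ is perfect and $G'$ maps onto it. Set $k=\lfloor n/2\rfloor$. The simple quotients of $P$ have more than three elements, and $3^k\geq 2k+1\geq n$. So by Theorem \ref{precise}, there are
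$$y_1,\ldots,y_k,\ z_1,\ldots,z_{4d}\in(G')^n$$
whose images, together with the diagonal, generate $P^n$.

Write $G^n=G^I\times G^J$, where $I=\{1,\ldots,k\}$ and $J=\{k+1,\ldots,n\}$, and decompose each $y_l$ accordingly as $y_l^Iy_l^J$. Let $g_{ij}\in G^n$ be the element with $b_j$ in coordinate $i$ and $1$ elsewhere. We put
$$h_{l,1}=g_{l,1}\,y_l^J,\qquad h_{k+l,1}=g_{k+l,1}\,y_l^I\qquad(1\leq l\leq k),$$
and $h_{ij}=g_{ij}$ for all other pairs $(i,j)$. Let $K$ be the subgroup generated by the $h_{ij}$, the $z_l$, and the diagonal copies $\Delta_I\subset G^I$ and $\Delta_J\subset G^J$ of $G$. Its rank is at most $nr+4d+2d$, so it remains to show that $K=G^n$.

The projection of $K$ to $G^I$ contains $\Delta_I$ and the $g_{ij}$ with $i\in I$, so it contains $N^I$. It also contains the projections of all the $y_l$ and $z_l$, so it maps onto $P^I$. Therefore $K$ projects onto $G^I$, and it follows that $K\cap G^I$ is normal in $G^I$. Taking commutators of $\Delta_I$ with the individual factors, we find that $(G')^I\subset K$. The same reasoning applies to $J$, so $(G')^n\subset K$. Finally, the $h_{ij}$ are congruent to the $g_{ij}$ modulo $(G')^n$, and so they generate $(G/G')^n$.
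\end{proof}

We end with three remarks. First, the induction proving Theorem \ref{precise} never revises an earlier choice, and if there are no finite simple quotients it can be continued forever with $k=1$. So if $G_1,G_2,\ldots$ are $d$-generator groups without nontrivial finite quotients, their Cartesian product has a $(5d+1)$-generator subgroup that projects onto every finite subproduct.

Second, Bridson \cite[Corollary 2.5]{bridson} shows that if $G$ is finitely presented, $H_1(G,\BZ)=H_2(G,\BZ)=0$, and all powers of $G$ have rank at most $m$, then $G^n$ has a presentation with $m$ generators and $O(\log n)$ relators. By Theorem \ref{main}, this applies with $m=5\rank(G)+1$ to every finitely presented group with $H_2(G,\BZ)=0$ and no nontrivial finite quotient.

Third, for $n\geq2$ at least $\weight(G)$ elements must be added to the diagonal in order to generate $G^n$. For if the diagonal and the pairs $(g_l,g_l')$ generate $G^2$, then the elements $g_l^{-1}g_l'$ normally generate $G$. Our count of $4\weight(G)+1$ additional elements is therefore optimal up to a constant factor. We do not know the best constant, or whether generating sets that do not contain a generating set of the diagonal can do substantially better.

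\appendix
\section{Rings and Maltsev Algebras}

Here we prove the extension of Theorem \ref{main} mentioned in the introduction. An algebraic structure $A$ is a \emph{Maltsev algebra} if it has a term operation $\mu$ with $\mu(x,y,y)=\mu(y,y,x)=x$. Groups, rings and Lie rings are examples. We write $\nabla$ for the total congruence $A\times A$, and call $A$ \emph{perfect} if it has no abelian quotient with more than one element. Kearnes, Kiss and Szendrei \cite{kks} proved that if $A$ is a perfect Maltsev algebra and $A^2$ is finitely generated, then $A^n$ is generated by $O(\log n)$ elements.

We need the following standard facts about a Maltsev algebra $A$; see \cite{fm}.
\begin{enumerate}
\item Every subalgebra of $A^2$ that contains the diagonal is a congruence.
\item Congruences permute, so that $\alpha\vee\beta=\alpha\circ\beta$.
\item The commutator $[\alpha,\beta]$ of congruences distributes over joins in each variable and satisfies $[\alpha,\beta]\leq\alpha\wedge\beta$. A quotient $A/\eta$ is perfect if and only if $[\nabla,\nabla]\vee\eta=\nabla$.
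\end{enumerate}

\begin{lemma}\label{comaximal}
Let $\alpha,\beta,\eta$ be congruences on a Maltsev algebra $A$, with $A/\eta$ perfect. If $\eta\vee\alpha=\eta\vee\beta=\nabla$, then $\eta\vee(\alpha\wedge\beta)=\nabla$.
\end{lemma}

\begin{proof}
By (3), we have $\nabla=\eta\vee[\eta\vee\alpha,\eta\vee\beta]\leq\eta\vee(\alpha\wedge\beta)$.
\end{proof}

\begin{theorem}\label{maltsev}
Let $A$ be a perfect Maltsev algebra that is generated by $d$ elements, and whose total congruence is generated by $w\geq1$ pairs. If $A$ has no finite quotient with more than one element, then every $A^n$ is generated by $d+4w+1$ elements.
\end{theorem}

\begin{proof}
Let $X$ be the set of maximal proper congruences of $A$, and define $V(\alpha)$ and $E(x,y)$ as in Section \ref{prelims}. Lemma \ref{compactness} remains true: the equality $V(\alpha)\cup V(\beta)=V(\alpha\wedge\beta)$ follows from Lemma \ref{comaximal}, and the rest of the proof needs only that $\nabla$ is finitely generated. Lemma \ref{patching} then follows from (2).

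Choose $o,a\in A^w$ so that the pairs $(o_l,a_l)$ generate $\nabla$. Then $E(a,o)=\emptyset$. The arguments of Sections \ref{shortlists} and \ref{adjusting} use only Lemmas \ref{compactness} and \ref{patching} and equation \eqref{twotuples}; the group law does not appear in them. So Proposition \ref{step} holds for $A$, once we read $o$ for $1\in G^w$, read $(o,o)$ for $1\in G^{2w}$, and take ``$p$ normally generates'' to mean that $E(p,(o,o))=\emptyset$.

We now construct $x_i=(t_i,p_i,q_i)\in A\times A^{2w}\times A^{2w}$ inductively, by applying that proposition to
$$\CA=\{(t_j,X):j<i\},\qquad \CC=\{(p_j,X),(q_j,X):j<i\}.$$
The first obstacle is locally avoidable because the simple quotients of $A$ are infinite, and $\CC(o,o)=\emptyset$ by induction. The resulting tuples satisfy $E(x_i,x_j)=\emptyset$ for $i\neq j$.

Let $K\subset A^n$ be generated by the diagonal and the $4w+1$ elements $(x_{1l},\ldots,x_{nl})$. By (1), the projection of $K$ to two coordinates $i\neq j$ is a congruence of $A$. It lies in no maximal congruence, so it is all of $A^2$. Writing $\eta_i$ for the kernel of the $i$th projection $K\to A$, this means that $\eta_i\vee\eta_j$ is the total congruence of $K$. By repeated use of Lemma \ref{comaximal}, so is $\eta_i\vee(\eta_1\wedge\cdots\wedge\eta_{i-1})$. It follows from (2) that the projection of $K$ to the first $i$ coordinates is the product of its projection to the first $i-1$ coordinates with $A$. By induction, $K=A^n$.
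\end{proof}

A ring or Lie ring is abelian in the above sense exactly when its multiplication is zero. So a ring with identity is perfect, and its total congruence is generated by the single pair $(0,1)$.

\begin{cor}
If $R$ is a $d$-generator ring with identity that has no nonzero finite quotient, then every $R^n$ is generated by $d+5$ elements. If $L=[L,L]$ is a $d$-generator Lie ring with no nonzero finite quotient, then every $L^n$ is generated by $5d+1$ elements.
\end{cor}

\end{document}
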